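\documentclass[onecolumn]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\W}{\mathsf{W}}
\newcommand{\TM}{\mathfrak{M}}
\newcommand{\cls}{\mathfrak{D}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\bS}{\mathbf{\Sigma}}
\newcommand{\bLa}{\mathbf{\Lambda}}
\newcommand{\bPi}{\mathbf{\Pi}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

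\title{Uncomputability of the Secrecy Rate Region of the Broadcast Channel with Degraded Receivers and an Eavesdropper}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a transmitter that sends two independent messages over a physically degraded broadcast channel and hides both from an external eavesdropper. Secret superposition coding is known to be optimal when the weaker receiver is less noisy than the eavesdropper, or when the eavesdropper is degraded with respect to the stronger receiver. We prove that without such an assumption the secrecy capacity region is uncomputable. This remains so when both receivers are more capable than the eavesdropper. Specifically, let $R_1$ be the rate of the stronger receiver. The largest value of $R_1+\lambda R_2$ has a single-letter formula for $\lambda\le1$. For every fixed rational $\lambda>1$, no algorithm approximates it within any constant from the finite table of transition probabilities. Hence no formula with a bounded number of channel uses and computably bounded auxiliary alphabets describes the region. The proof is a reduction from $\mathrm{MIP}^*=\mathrm{RE}$. It combines universal hashing with a low signal-to-noise analysis of a Gaussian channel that holds for all input distributions and all block lengths.
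\end{abstract}

\section{Introduction}
The mathematical study of secrecy began with Shannon \cite{shannon}, whose legitimate parties share a key. Wyner \cite{wyner} showed that channel noise can take the place of the key, and he found the secrecy capacity when the eavesdropper is degraded with respect to the receiver. Csisz\'ar and K\"orner \cite{ck} then removed the degradedness assumption. With one receiver, therefore, every eavesdropper leads to a single-letter formula.

The Broadcast Channel with an Eavesdropper (BCE) has two legitimate receivers, with outputs $Y_1$ and $Y_2$, and an eavesdropper with output $Z$. Bagherikaram, Motahari and Khandani \cite{bmk} proved that if $X\to Y_1\to Y_2\to Z$ is a Markov chain, then the secrecy capacity region is the closed convex hull of the pairs satisfying
\begin{equation}\label{eq:sup}
R_1\le I(X;Y_1|U)-I(X;Z|U),\qquad R_2\le I(U;Y_2)-I(U;Z)
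\end{equation}
for some $P(u,x)$. Ekrem and Ulukus \cite{eu} independently found the region under the weaker assumption that $X\to Y_1\to Y_2$ and $Y_2$ is less noisy than $Z$, and they allowed any number of receivers. Benammar and Piantanida \cite{bp} solved the case in which $Y_1$ is less noisy than $Y_2$ and $Z$ is degraded with respect to $Y_1$. They also treated deterministic receivers with an arbitrary eavesdropper. The Gaussian multiple-antenna BCE is solved without any ordering \cite{eumimo}.

These results leave open the counterpart of the step from \cite{wyner} to \cite{ck}: the receivers are degraded, $X\to Y_1\to Y_2$, and the eavesdropper is arbitrary. Deleting any one of the three outputs gives a solved problem. A remark in \cite[Section IV]{bmk} asserts that (\ref{eq:sup}) is still the answer.

Several classical coding schemes are now known to be suboptimal for unordered receivers. Examples are superposition coding for three receivers with two degraded message sets \cite{ny} and Marton's scheme for two receivers \cite{hll}. Salek and Smith \cite{ss} describe the broadcast capacity region by one channel use with auxiliary alphabets of unbounded size, which does not by itself give an algorithm. Wydaeghe \cite{wyd} proves that the capacities of Gaussian relay networks and of many-user Gaussian interference channels are uncomputable, and surveys related results for discrete networks. None of these results applies to a degraded pair of receivers.

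In this paper we show that the open case has no computable solution. We prove this under the additional restriction that the weaker receiver is more capable than the eavesdropper. Thus the less noisy hypothesis of \cite{eu} cannot be relaxed to the next standard ordering, whatever computable formula is put in place of (\ref{eq:sup}). The result holds for each fixed rational weight $\lambda>1$ in the objective $R_1+\lambda R_2$, while the weights $\lambda\le1$ are covered by \cite{ck}.

Undecidability enters through the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Ji, Natarajan, Vidick, Wright and Yuen \cite{mip}. The channels and codes themselves are classical. The closest work in method is \cite{wyd}, which uses the same theorem and also represents projections by the covariances of Gaussian signals over a block. There, orthogonality is enforced by interference among many senders. We have one sender and three outputs, and need a different mechanism. Our passage from games to graphs is a variant of those in \cite{mrv,mssv}. The use of side information of small rate in our converse is in the spirit of the pinning method \cite{mont}.

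Section II gives the model and the result that we quote from complexity theory. Section III states the main theorem and its consequences. Section IV embeds an entropy maximization problem in a BCE, and Section V constructs Gaussian instances of that problem which encode the halting problem. Section VI concludes. The longer proofs are in the appendices.

\section{Preliminaries}
Random variables are written in capitals, except for real random vectors, which are in lower case. Matrices are bold, $\preceq$ is the positive semidefinite order, and $\|\cdot\|$ is the Euclidean or Frobenius norm. Logarithms are natural. We write $I(p,P)$ for the mutual information across a channel $P$ with input distribution $p$. To compute a real number means to produce a program that approximates it to any accuracy.

A BCE $\W$ is a memoryless channel $P(y_1,y_2,z|x)$ with finite alphabets. A stochastic encoder maps independent uniform messages $W_1,W_2$ of rates $R_1,R_2$ to $X^n$, and receiver $j$ estimates $W_j$ from $Y_j^n$.

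\begin{defi}
A pair $(R_1,R_2)$ is achievable if, along some sequence of codes, the error probability and $\frac1nI(W_1,W_2;Z^n)$ both tend to zero. The secrecy capacity region $\mathcal{C}(\W)$ is the closure of the set of achievable pairs. For $\lambda\ge0$ we put
\[
\Gamma_\lambda(\W)=\max\{R_1+\lambda R_2:(R_1,R_2)\in\mathcal{C}(\W)\}.
\]
\end{defi}

This is the secrecy criterion of \cite{bmk,eu,bp}. An output $Y$ is \emph{more capable} than $Z$ if $I(X;Y)\ge I(X;Z)$ for all $P(x)$. It is \emph{less noisy} if $I(U;Y)\ge I(U;Z)$ for all $P(u,x)$.

\begin{defi}
The class $\cls$ consists of the BCEs with rational transition probabilities such that $P(y_1,y_2,z|x)=P(y_1,z|x)P(y_2|y_1)$ and $Y_2$ is more capable than $Z$.
\end{defi}

A \emph{game} consists of a finite question set $\mathcal{Q}$, a finite answer set $\mathcal{O}$, a rational distribution on $\mathcal{Q}^2$, and a rule that declares each answer pair to each question pair winning or losing. A \emph{strategy} assigns to every question $x$ orthogonal projections $(\bPi_{x,a})_{a\in\mathcal{O}}$ that sum to the identity, all on one space $\mathbb{C}^n$ with $n$ finite. It answers $(x,y)$ by $(a,b)$ with probability $\frac1n\tr(\bPi_{x,a}\bPi_{y,b})$. The following statement is due to \cite{mip}. In this form it is contained in \cite[Theorem 1.1]{bcv}.

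\begin{lem}\label{lem:mip}
From a Turing machine $\TM$ one can compute a game with these properties. If $\TM$ halts, some strategy wins with probability $1$. If $\TM$ never halts, every strategy wins with probability at most $1/2$.
\end{lem}

\section{The Capacity Region of the BCE with Degraded Receivers}
We begin with the description of the region by (\ref{eq:sup}) over arbitrarily long blocks.

\begin{lem}\label{lem:multi}
Let $\W\in\cls$. If $\lambda\le1$, then $\Gamma_\lambda(\W)=\max_{P(x)}[I(X;Y_1)-I(X;Z)]$. If $\lambda>1$, then $\Gamma_\lambda(\W)=\sup_n\Gamma^{(n)}_\lambda(\W)$, where
\begin{equation}\label{eq:multi}
\Gamma_\lambda^{(n)}(\W)=\frac1n\max_{P(u,x^n)}\Big\{\lambda\big[I(U;Y_2^n)-I(U;Z^n)\big]+\big[I(X^n;Y_1^n|U)-I(X^n;Z^n|U)\big]\Big\}.
\end{equation}
\end{lem}
\begin{IEEEproof}
Receiver 1 can simulate receiver 2. Hence $R_1+R_2$ is at most the secrecy capacity of the wire-tap channel $(Y_1,Z)$, and this rate is attained with $R_2=0$. The first claim is then the formula of \cite{ck} for a more capable receiver.

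Let $\lambda>1$. Given a code, set $U=W_2$. Fano's inequality and the secrecy condition give
\[
nR_2\le I(U;Y_2^n)-I(U;Z^n)+o(n),\qquad nR_1\le I(W_1;Y_1^n|U)-I(W_1;Z^n|U)+o(n).
\]
By Lemma \ref{lem:hybrid} of Appendix \ref{app:lem}, $I(X^n;Y_1^n|W_1,U)-I(X^n;Z^n|W_1,U)\ge0$. Adding this to the second bound proves the converse.

The second bracket in (\ref{eq:multi}) is nonnegative by the same lemma. If the first bracket is negative, replacing $U$ by a constant does not decrease the objective, because $I(U;Y_1^n)\ge I(U;Y_2^n)$. So we may assume that both are nonnegative. For degraded receivers and any eavesdropper, secret superposition coding achieves every nonnegative pair satisfying (\ref{eq:sup}); see \cite[Theorem 1]{bmk}, or \cite[Theorem 2]{bp} with $T$ constant, $Q=U_2=U$ and $U_1=X$. Apply this to $n$ uses of $\W$.
\end{IEEEproof}

Our main result is that the supremum over $n$ cannot be evaluated.

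\begin{thm}\label{th:main}
Fix a rational number $\lambda>1$. There is an algorithm that takes a Turing machine $\TM$ and a positive integer $\Delta$, and returns a channel $\W\in\cls$ and a rational number $\Gamma_*$ such that
\begin{IEEEeqnarray*}{rl}
\Gamma_\lambda(\W)\ge\Gamma_*+\Delta\quad&\text{if $\TM$ halts},\\
\Gamma_\lambda(\W)\le\Gamma_*\quad&\text{if $\TM$ never halts}.
\end{IEEEeqnarray*}
\end{thm}
The proof is in Appendix \ref{app:main}. It combines Theorems \ref{th:embed}--\ref{th:gauss} below.

\begin{cor}\label{cor}
Fix a rational $\lambda>1$ and a constant $\Delta>0$.
\begin{enumerate}
\item No algorithm estimates $\Gamma_\lambda(\W)$ within $\Delta$ for all $\W\in\cls$.
\item It is undecidable whether a given rational pair belongs to $\mathcal{C}(\W)$, for $\W\in\cls$.
\item For every $n$ there is a $\W\in\cls$ with $\Gamma_\lambda(\W)>\Gamma^{(n)}_\lambda(\W)+\Delta$. The same is true if $n$ is any computable function of $\W$.
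\end{enumerate}
\end{cor}
\begin{IEEEproof}
An algorithm as in 1) would decide the halting problem, by Theorem \ref{th:main} with a gap larger than $2\Delta$. A membership test, applied to the finitely many relevant integer pairs, would give $\Gamma_\lambda$ within $1+\lambda$. Finally, $|\mathcal{U}|\le|\mathcal{X}|^n$ suffices in (\ref{eq:multi}), so $\Gamma_\lambda^{(n)}$ is computable and 3) follows from 1).
\end{IEEEproof}

\begin{rem}
Part 3) with $n=1$ disproves the assertion in \cite{bmk} that (\ref{eq:sup}) is the capacity region whenever the legitimate receivers are degraded. Part 1) shows that the assertion cannot be repaired by channel prefixing, time sharing, further layers or binning. Any formula whose support function can be approximated by an algorithm is wrong, by arbitrarily large amounts, on some channels in $\cls$.
\end{rem}

\begin{rem}
The theorem is sharp in two respects. By Lemma \ref{lem:multi} it fails for $\lambda\le1$. By \cite{eu} it fails if ``more capable'' is replaced by ``less noisy'' in the definition of $\cls$.
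\end{rem}

\begin{rem}
The alphabets of $\W$ depend on $\TM$. We rule out a single algorithm for the class. We do not claim that $\Gamma_\lambda(\W)$ is a noncomputable real number for any one channel.
\end{rem}

\section{Embedding an Entropy Problem in a BCE}
From now on $\lambda>1$ is a fixed rational number and $\mu=\lambda-1$. In this section we replace the BCE by a problem with fewer structural restrictions.

\begin{defi}
A \emph{core} consists of a finite set $\mathcal{S}$, a function $r:\mathcal{S}\to\mathbb{R}$ with computable values, and three channels $P_A,P_C,P_E$ from $\mathcal{S}$ to finite sets. Their transition probabilities are rational, those of $P_E$ are positive, and the outputs $A,C,E$ are conditionally independent given the input $S$.
\end{defi}

Let $0<\theta\le1$. For finite random variables $(U,S^n)$, let $\bar p$ be the average of the laws of $S_1,\dots,S_n$, and put
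\begin{equation}\label{eq:Phi}
\Phi_\theta(S^n|U)=\lambda I(\bar p,P_C)+\E_{\bar p}\,r+\frac1n\Big[\theta I(S^n;A^n|C^n,U)+\mu I(S^n;E^n|U)-\mu I(S^n;C^n|U)\Big].
\end{equation}
We write $\Phi_\theta(S^n)$ when $U$ is constant. Let $\Theta_\theta$ be the supremum of (\ref{eq:Phi}) over $n$ and $(U,S^n)$. A constant $U$ gives the same supremum. To see this, concatenate independent blocks with the laws $P_{S^n|U=u}$, in proportions that approach $P(u)$.

\begin{thm}\label{th:embed}
Given a core and rational numbers $\theta\in(0,1]$, $\ell\ge0$ and $\eta>0$, one can compute a channel $\W\in\cls$, an integer $k\ge1$ and a real number $c_0$ such that
\begin{equation}\label{eq:embup}
\tfrac1k\Gamma_\lambda(\W)-c_0\le\Theta_\theta+\eta,
\end{equation}
and such that every $S^n$ with $H(A^n|C^n)\ge n\ell$ satisfies
\begin{equation}\label{eq:emblow}
\tfrac1k\Gamma_\lambda(\W)-c_0\ge\Phi_\theta(S^n)-\theta\big(\tfrac1nH(A^n|C^n)-\ell\big)-\eta.
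\end{equation}
\end{thm}
The proof is in Appendix \ref{app:embed}.

Roughly speaking, receiver 2 sees $C$, receiver 1 sees $C$ and a hash of $A$, and the eavesdropper sees a masked copy of $E$. The hash has rate $\ell$, so its conditional entropy is at most $\min\{H(A^n|C^n),n\ell\}$. This minimum lies below $\theta H(A^n|C^n)+(1-\theta)n\ell$ for every $\theta\in[0,1]$. We can therefore make $\theta$ as small as we like while $\lambda$ stays fixed.

\section{A Gaussian Core}
\subsection{The Matrix Problem}
We view a matrix $\bK$ of order $nd$ as an $n\times n$ array of $d\times d$ blocks. Let $\bar\bK$ be the average of its $n$ diagonal blocks, and let $\tau=\frac1n\tr$. A $d\times d$ matrix $\bD$ is identified with $\bI_n\otimes\bD$.

\begin{thm}\label{th:matrix}
From a Turing machine $\TM$ one can compute an integer $d$, real positive definite $d\times d$ matrices $\bD,\bS,\bLa$ with $\frac18\bI\preceq\bD\preceq\frac12\bI$ and $\bS\prec\bD$, and a rational $\gamma>0$, such that the following hold.
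\begin{enumerate}
\item For all $n$ and $0\preceq\bK\preceq\bD$, we have $\tau(\bK^2)\le\tr(\bLa\bar\bK)$.
\item If $\TM$ halts, then for some $n$ there is a symmetric $\bK$ with $\bK\bD^{-1}\bK=\bK$, all of whose diagonal blocks equal $\bS$, and with $\tau(\bK^2)=\tr(\bLa\bS)$.
\item If $\TM$ never halts, then for all $n$, all $0\preceq\bK\preceq\bD$ and all $\bS'\succeq\bar\bK$,
\begin{equation}\label{eq:gap}
\tr(\bLa\bS')-\tau(\bK^2)+\|\bS'-\bS\|^2\ge\gamma.
\end{equation}
\end{enumerate}
\end{thm}
The proof is in Appendix \ref{app:matrix}.

\subsection{Channel Model}
We now use (\ref{eq:Phi}) with Gaussian channels, which are made finite in Appendix \ref{app:main}. Let $\delta>0$ be small and $\theta=\mu\delta/3$. An input letter is $s=(z,v)\in\mathbb{R}^d\times\mathbb{R}^d$, and we put $x=(z+v)/2$. The outputs are
\begin{equation}\label{eq:gauss}
C=\sqrt\delta\,x+\mathcal{N}(0,\bI),\qquad A=v+\mathcal{N}(0,\bI-\bD),\qquad E=z+\mathcal{N}(0,\bI-\bD),
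\end{equation}
with independent noises. Let $Q_0=\mathcal{N}(0,\bI)$ and $Q_1=\mathcal{N}(0,\bI+\delta\bS)$. We take $r$ to be the quadratic polynomial
\[
r(s)=-\lambda D(P_{C|s}\|Q_1)+\mu\Big[D(P_{C|s}\|Q_0)-\frac\delta3D(P_{A|s}\|Q_0)-D(P_{E|s}\|Q_0)-\frac{\delta^2}{12}x^T\bLa x\Big].
\]
For an input $S^n$, let $\bS'=\frac1n\sum_i\E[x_ix_i^T]$, let $\bar P_C$ be the output law of $P_C$ under $\bar p$, and put
\[
D_C=\tfrac1nD(P_{C^n}\|Q_0^n),\qquad D_A=\tfrac1nD(P_{A^n|C^n}\|Q_0^n|P_{C^n}),\qquad D_E=\tfrac1nD(P_{E^n}\|Q_0^n).
\]
The identity $I(S;Y)=\E D(P_{Y|S}\|Q)-D(P_Y\|Q)$ and its conditional form turn (\ref{eq:Phi}) into
\begin{equation}\label{eq:PhiG}
\Phi_\theta(S^n)=-\lambda D(\bar P_C\|Q_1)+\mu\Big[D_C-\frac\delta3D_A-D_E-\frac{\delta^2}{12}\tr(\bLa\bS')\Big].
\end{equation}

\begin{thm}\label{th:gauss}
From $\TM$ one can compute positive constants $c_1,c_2,\delta_0$ such that the following hold for $0<\delta\le\delta_0$.
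\begin{enumerate}
\item If $\TM$ halts, then for some $n$ there is a centered Gaussian $S^n$, whose letters have $\Cov(z_i)=\Cov(v_i)=\bD$ and $\Cov(z_i,v_i)=2\bS-\bD$, such that
\[
\Phi_\theta(S^n)\ge-c_1\delta^3,\qquad\Big|\tfrac1nI(S^n;A^n|C^n)+\tfrac12\log\det(\bI-\bD)+\tfrac\delta2\tr(\bLa\bS)\Big|\le c_1\delta^2.
\]
\item If $\TM$ never halts, then $\Phi_\theta(S^n)\le-c_2\delta^2$ for every $n$ and every $S^n$ that takes finitely many values.
\end{enumerate}
\end{thm}
The proof is in Appendix \ref{app:gauss}.

The penalties $D_E$ and $D_A$ push the covariances of the blocks $z^n$ and $v^n$ towards $\bD$. The covariance $\bK$ of their average then satisfies $\bK\preceq\bD$, and for Gaussian inputs the reward $D_C$ is about $\delta^2\tau(\bK^2)/4$. The difficulty is the converse for arbitrary inputs. A code may, for example, contain a hidden variable that becomes decodable at some signal-to-noise ratio, and then its covariance says little about $D_C$.

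\section{Conclusion}
We have determined the status of the BCE with degraded receivers and an arbitrary eavesdropper. Its secrecy capacity region is given by secret superposition coding over long blocks when the receivers are more capable than the eavesdropper. Already in that case, no computable block length and no other computable formula comes within a constant of the region. This holds in every rational direction that favors the weaker receiver. Whether one fixed channel can have a noncomputable region remains open.

\appendices
\section{Proof of Theorem \ref{th:main}}\label{app:main}
In all appendices, $\lesssim$ and $O(\cdot)$ hide constants that are computable from $\lambda$ and $\TM$ and do not depend on $n$, on the input distribution, or on the small parameters. Fix a rational $\delta\le\delta_0$ with $\theta=\mu\delta/3\le1$.

1) \textit{A finite input alphabet}: The Gaussian law of a single letter in part 1) of Theorem \ref{th:gauss} is known, whether or not $\TM$ halts. Choose a rounding map $s\mapsto[s]$ onto a finite grid $\mathcal{S}$ such that $\E\|S-[S]\|^2\le\delta^6$ under this law. The law $p_0$ of $[S]$ is computable. Write $I(S^n;A^n|C^n)=I(S^n;A^n,C^n)-I(S^n;C^n)$. Every mutual information in (\ref{eq:Phi}) is then a constant plus the entropy of a bounded linear image of the input in standard Gaussian noise. By Lemma \ref{lem:lip}, and since $r$ is quadratic, rounding every letter of the Gaussian $S^n$ changes $\Phi_\theta(S^n)$ and $\frac1nI(S^n;A^n|C^n)$ by $O(\delta^3)$.

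2) \textit{Finite output alphabets}: Replace each channel $P$ in (\ref{eq:gauss}), restricted to $\mathcal{S}$, by a finite channel $P'$ with positive rational entries such that $\max_p|I(p,P)-I(p,P')|<\delta^3$. Such a channel exists: quantize the output finely, use Dini's theorem for uniformity in $p$, and perturb the entries. It can be found by search, because the maximum is computable. Keep $r$ unchanged. By Lemma \ref{lem:hybrid}, applied to one channel at a time, the two quantities above change by $O(\delta^3)$ for every law on $\mathcal{S}^n$. We now have a core.

3) \textit{The gap}: If $\TM$ never halts, this core has $\Theta_\theta\le-c_2\delta^2+O(\delta^3)$. If $\TM$ halts, the rounded input has $\Phi_\theta\ge-O(\delta^3)$. For this input,
\[
\tfrac1nH(A^n|C^n)=\tfrac1nI(S^n;A^n|C^n)+\sum_sp_0(s)H(A|S=s),
\]
which by Theorem \ref{th:gauss} is within $O(\delta^2)$ of a number that we can compute. So we can compute a rational $\ell\ge0$ such that $0\le\frac1nH(A^n|C^n)-\ell\lesssim\delta^2$ in the halting case. Apply Theorem \ref{th:embed} with $\eta=\delta^3$. Since $\theta\lesssim\delta$, we obtain
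\[
\tfrac1k\Gamma_\lambda(\W)-c_0\ \begin{cases}\ge-O(\delta^3)&\text{if $\TM$ halts},\\ \le-c_2\delta^2+O(\delta^3)&\text{otherwise}.\end{cases}
\]
For a computable choice of $\delta$, the two bounds differ by at least $c_2\delta^2/2$. The product of $m$ copies of $\W$ is in $\cls$ by Lemma \ref{lem:hybrid}, and its capacity region is $m\,\mathcal{C}(\W)$. Take $m$ so large that the gap exceeds $\Delta+1$, and choose $\Gamma_*$ accordingly. \hfill$\blacksquare$

\section{Proof of Theorem \ref{th:embed}}\label{app:embed}
We write $h_A(s)=H(A|S=s)$ and $h_E(s)=H(E|S=s)$.

1) \textit{Reduction to $\theta=1$}: Let $\mathcal{A}$ be the alphabet of $A$. Choose $k$ with $2\log2+\sqrt{k|\mathcal{A}|}\le k\eta/2$, and put $M=\lfloor\exp(k\ell)\rfloor$. Define a new core, marked by a star, on the input set $\mathcal{S}^k$. Its outputs are
\[
C^*=C^k,\qquad E^*=E^k,\qquad A^*=(F,F(A^k)),
\]
where $F:\mathcal{A}^k\to\{1,\dots,M\}$ is a uniformly random function, drawn afresh at each use. Put
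\[
r^*(s^k)=\sum_{j=1}^k\big[r(s_j)-\theta h_A(s_j)\big]+H(F(A^k)|F,S^k=s^k)-(1-\theta)k\ell.
\]
An input of length $N$ for the new core is an input $S^{kN}$ for the old one. Let $H^*$ be the entropy of the $N$ hash values given the $N$ functions, $C^{kN}$ and $U$. Substitution in (\ref{eq:Phi}) gives
\begin{equation}\label{eq:hinge}
\tfrac1k\Phi_1^*=\Phi_\theta(S^{kN}|U)+\frac\lambda k\big[I(\bar p^*,P_C^k)-kI(\bar p,P_C)\big]+\frac{H^*-\theta H(A^{kN}|C^{kN},U)-(1-\theta)kN\ell}{kN}.
\end{equation}
The middle term is nonpositive by subadditivity and concavity of mutual information. So is the last term, because $H^*\le\min\{H(A^{kN}|C^{kN},U),kN\ell\}$. Thus $\Theta_1^*\le k\Theta_\theta$.

For the other direction, let $h=\frac1nH(A^n|C^n)\ge\ell$. Form $k$ independent sequences. Each is a concatenation of independent copies of $S^n$, shifted by a uniform offset in $\{0,\dots,n-1\}$. Let $U$ be the list of offsets, and let the $i$th new input letter consist of the $i$th symbols of the $k$ sequences, for $1\le i\le N$. Then $\bar p^*=\bar p^{\otimes k}$, so the middle term of (\ref{eq:hinge}) vanishes. As $N\to\infty$, we have $\Phi_\theta(S^{kN}|U)\to\Phi_\theta(S^n)$ and $\frac1{kN}H(A^{kN}|C^{kN},U)\to h$.

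Fix a time $i$. Let $A_j$ be the $A$-output of sequence $j$ at that time. Let $V_j$ consist of the offset of this sequence, all $C$-outputs of its current copy of $S^n$, and the earlier $A$-outputs of that copy. The pairs $(A_j,V_j)$ are i.i.d., and $H(A_j|V_j)=h$ by the chain rule. The variables $\iota_j=-\log P(A_j|V_j)$ have mean $h$ and second moment at most $|\mathcal{A}|$, since $p\log^2p\le1$ on $[0,1]$. The chain rule over time and Lemma \ref{lem:hash} give
\begin{IEEEeqnarray*}{rCl}
H^*/N&\ge&H(F(A^k)|F,V^k)\ \ge\ -\E\log\big(\exp(-\textstyle\sum_j\iota_j)+1/M\big)\\
&\ge&\E\min\{\textstyle\sum_j\iota_j,\log M\}-\log2\ \ge\ k\ell-2\log2-\sqrt{k|\mathcal{A}|}.
\end{IEEEeqnarray*}
Hence (\ref{eq:hinge}) yields $\frac1k\Theta_1^*\ge\Phi_\theta(S^n)-\theta(h-\ell)-\eta/2$.

It remains to construct $\W\in\cls$ with $\Gamma_\lambda(\W)$ within $\eta/2$ of $\Theta_1^*$ plus a computable constant. We drop the stars.

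2) \textit{The channel}: Choose integers $J\ge\lambda$ and $b$ such that $\lambda h_E-r+b\ge0$ on $\mathcal{S}$. Choose a prime $q$ so large that
\begin{itemize}
\item $\mathcal{S}$ and the alphabet of $E$ can be regarded as subsets of $\F_q$,
\item every entry of $P_E$ is at least $1/(q-1)$,
\item $\lambda h_E-r+b\le\log q$ and $\lambda/q\le\eta/4$.
\end{itemize}
For each $s$, choose a rational law on $\F_q$ whose entropy $c(s)$ is within $\eta/4$ of $\lambda h_E(s)-r(s)+b$. The input is
\[
X=(S,B,T_0,T_1,\dots,T_J)\in\mathcal{S}\times\F_q^2\times\F_q^{J+1}.
\]
At each use the channel passes $S$ through the core. It also draws, independently, a variable $\xi$ with the law chosen for $S$, and uniform variables $\alpha_1,\dots,\alpha_J\in\F_q\setminus\{0\}$, $\beta\in\F_q^2$ and $L\in\{1,\dots,J\}$. Put $G_0=T_0+\xi$, $G_j=(\alpha_j,S+\alpha_jT_j)$ for $j\ge1$, and $G=(G_1,\dots,G_J)$. The outputs are
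\[
Y_1=(B,C,A,G_0,G),\qquad Y_2=(B,C,L,G_L),\qquad Z=(\beta,E+\beta\cdot B).
\]
Clearly $Y_2$ is physically degraded with respect to $Y_1$.

3) \textit{The ordering}: For every input distribution,
\[
I(X;Y_2)\ge H(B)+\frac1J\sum_{j=1}^JH(S+\alpha_jT_j|\alpha_j,B),\qquad I(X;Z)\le H(B)+I(S;E|B).
\]
Condition on a value of $B$, let $p$ be the law of $S$, and put $\kappa=1/(q-1)$. Two pairs $(s,t)$ and $(s',t')$ with $s\ne s'$ have $s+\alpha t=s'+\alpha t'$ for at most one $\alpha$. By Lemma \ref{lem:hash}, each entropy in the sum is therefore at least $-\E\log[p(S)+\kappa(1-p(S))]$. This is at least $I(S;E)$, because
\[
P(e)\ge p(s)P_E(e|s)+\kappa(1-p(s))\ge P_E(e|s)\,[p(s)+\kappa(1-p(s))].
\]
Thus $Y_2$ is more capable than $Z$, and $\W\in\cls$.

4) \textit{Converse}: The expression in braces in (\ref{eq:multi}) equals $\lambda\Psi_1+\Psi_2$, where
\begin{IEEEeqnarray*}{rCl}
\Psi_1&=&I(X^n;Y_2^n)-I(X^n;Z^n),\\
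\Psi_2&=&I(X^n;Y_1^n|U)-\lambda I(X^n;Y_2^n|U)+\mu I(X^n;Z^n|U).
\end{IEEEeqnarray*}
Inputs with different values of $B$ give the same $E+\beta\cdot B$ with probability $1/q$. By Lemma \ref{lem:hash} and Jensen's inequality, in a single use
\[
H(B)-H(Z|\beta)\le\E\log\Big(1+\frac1{qP(B)}\Big)\le\log(1+q).
\]
Since $I(X;Z)=H(Z|\beta)-\E h_E(S)$, Lemma \ref{lem:hybrid} gives $H(B^n)-I(X^n;Z^n)\le n[\log(1+q)+\E_{\bar p}h_E]$. Also $I(X^n;Y_2^n)\le H(B^n)+nI(\bar p,P_C)+n\log q$. Hence
\begin{equation}\label{eq:Psi1}
\Psi_1\le n\big[2\log q+1/q+\E_{\bar p}h_E+I(\bar p,P_C)\big].
\end{equation}

Put $U'=(U,B^n)$ and $I_G=I(X^n;G^n|C^n,U')$, so that $I_G\le nJ\log q$. Then
\begin{IEEEeqnarray*}{rCl}
I(X^n;Y_1^n|U)&\le&H(B^n|U)+I(S^n;A^n,C^n|U')+I_G+n(\log q-\E_{\bar p}c),\\
I(X^n;Y_2^n|U)&\ge&H(B^n|U)+I(S^n;C^n|U')+I_G/J,\\
I(X^n;Z^n|U)&\le&H(B^n|U)+I(S^n;E^n|U').
\end{IEEEeqnarray*}
For the second line, note that the $J$ cyclic shifts of $L^n$ have the same law. They select disjoint parts of $G^n$, which are conditionally independent given $X^n$ and together make up $G^n$. So the line follows by subadditivity. The terms $H(B^n|U)$ cancel in $\Psi_2$, and $J\ge\lambda$. Therefore
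\begin{equation}\label{eq:Psi2}
\Psi_2\le I(S^n;A^n|C^n,U')+\mu I(S^n;E^n|U')-\mu I(S^n;C^n|U')+n\big[(J+1-\lambda)\log q-\E_{\bar p}c\big].
\end{equation}
With $c_*=(\lambda+J+1)\log q-b$, Lemma \ref{lem:multi} now gives $\Gamma_\lambda(\W)\le c_*+\Theta_1+\eta/2$.

5) \textit{Achievability}: Take any $(U,S^n)$. Replace it by $m$ independent copies whose $N=mn$ positions are permuted uniformly at random, and include the permutation in $U$. This does not change $\Phi_1$. Now $C^N$ is exchangeable, so it is uniform on each type class, and its type converges in probability to the output law under $\bar p$. Hence $I(S^N;C^N)\ge NI(\bar p,P_C)-o(N)$ as $m\to\infty$.

Let all the symbols $B$ and $T_j$ be uniform and independent of everything else, and use $U'=(U,B^N)$ as the auxiliary variable in (\ref{eq:multi}). The values $G_0$ and $S+\alpha_jT_j$ are then uniform and independent of the core variables, so (\ref{eq:Psi2}) holds with equality. Since $I(X^N;Z^N)\le N(\log q-\E_{\bar p}h_E)$, we also have
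\[
\Psi_1\ge N\big[2\log q+\E_{\bar p}h_E\big]+I(S^N;C^N).
\]
Thus $\Gamma_\lambda(\W)\ge c_*+\Theta_1-\eta/4$. Together with steps 1) and 4), this proves the theorem with $c_0=c_*/k$. \hfill$\blacksquare$

\section{Proof of Theorem \ref{th:matrix}}\label{app:matrix}
Put $\|\bM\|_\tau^2=\tau(\bM^T\bM)$. We first convert the game into an orthogonality problem in which all ranks are prescribed.

\begin{lem}\label{lem:graph}
From $\TM$ one can compute a graph on $\{1,\dots,d\}$, an integer $\omega\ge2$ and a rational $\eta_0>0$ with the following properties.
\begin{enumerate}
\item If $\TM$ halts, then for some $n$ there are real $n\times n$ orthogonal projections $\bP_1,\dots,\bP_d$, with all diagonal entries equal to $1/\omega$, such that $\bP_j\bP_l=0$ on every edge $jl$.
\item If $\TM$ never halts, then for no $n$ are there real matrices $0\preceq\bP_j\preceq2\bI_n$ such that $\|\bP_j^2-\bP_j\|_\tau$, $|\tau(\bP_j)-1/\omega|$ and, on every edge, $\|\bP_j\bP_l\|_\tau$ are all at most $\eta_0$.
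\end{enumerate}
\end{lem}
\begin{IEEEproof}
Take the game of Lemma \ref{lem:mip}. Let $\mathcal{V}=\mathcal{Q}\times\mathcal{O}$ and $\omega=1+|\mathcal{V}|$. Call $((x,a),(y,b))$ \emph{bad} if $(x,y)$ has positive probability and $(a,b)$ loses on it. The vertices are a symbol $o$, the questions $x\in\mathcal{Q}$, and two copies $v,v'$ of each $v\in\mathcal{V}$. The edges are as follows.
\begin{itemize}
\item The set $\{o\}\cup\{v':v\in\mathcal{V}\}$ is a clique, of size $\omega$.
\item For each $x$, the set $\{x\}\cup\{(x,a):a\in\mathcal{O}\}\cup\{(y,b)':y\ne x,\ b\in\mathcal{O}\}$ is a clique, of size $\omega$.
\item The vertex $o$ is joined to every question, and $v$ is joined to $w'$ whenever $w\ne v$.
\item If $(v,w)$ is bad, then $v$ is joined to $w$ when $w\ne v$, and to $o$ when $w=v$.
\end{itemize}

Suppose that $(\bPi_v)$ wins with certainty. Then $\bPi_v\bPi_w=0$ for all bad pairs. Let $\mathbf{e}_o$ and $\mathbf{e}_v$, $v\in\mathcal{V}$, be the coordinate projections of $\mathbb{C}^\omega$, and put
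\[
\bP_o=\bI\otimes\mathbf{e}_o,\quad\bP_{v'}=\bI\otimes\mathbf{e}_v,\quad\bP_v=\bPi_v\otimes\mathbf{e}_o+(\bI-\bPi_v)\otimes\mathbf{e}_v,\quad\bP_x=\sum_a\bPi_{x,a}\otimes\mathbf{e}_{(x,a)}.
\]
These projections have normalized trace $1/\omega$ and are orthogonal along edges. Tensor them with an identity matrix of the same order, and write them in an orthonormal basis of maximally entangled vectors (the generalized Bell basis). Every diagonal entry then equals $1/\omega$. Finally, replace each complex entry $a+ib$ by $\left(\begin{smallmatrix}a&-b\\b&a\end{smallmatrix}\right)$. This proves 1).

For 2), suppose that such matrices exist, and write $\approx$ for equality up to $O(\sqrt{\eta_0})$ in $\|\cdot\|_\tau$. All matrices below have bounded operator norm, so these relations may be added and multiplied. Rounding eigenvalues at $1/2$ moves $\bP_j$ by at most $2\eta_0$, so we may assume that the $\bP_j$ are projections. On a clique of size $\omega$,
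\[
\Big\|\bI-\sum_j\bP_j\Big\|_\tau^2=1-\sum_j\tau(\bP_j)+\sum_{j\ne l}\tau(\bP_j\bP_l)\lesssim\eta_0.
\]
Put $\bR_v=\bP_o\bP_v\bP_o$. Multiplying the relation for the second clique by $\bP_o$ on both sides gives $\sum_a\bR_{x,a}\approx\bP_o$. If $v\ne w$, then $\bP_v\bP_{u'}\bP_w\approx0$ for every $u\in\mathcal{V}$, so the first clique gives $\bP_v\bP_o\bP_w\approx\bP_v\bP_w$. Therefore $\bR_v\bR_w\approx0$ whenever $v$ and $w$ are distinct answers to one question. The same holds for every bad pair; for a bad pair $(v,v)$ we have $\bR_v\approx0$.

Restrict all $\bR_v$ to the range of $\bP_o$, which has dimension at least $n/(2\omega)$. Number the answers $1,2,\dots$, and put $\bM_x=\sum_aa\bR_{x,a}$. Then $(\bM_x-a\bI)\bR_{x,a}\approx0$. Let $\bPi_{x,a}$ be the spectral projection of $\bM_x$ onto the reals whose nearest answer is $a$, with ties broken downwards. For $b\ne a$ we get $\bPi_{x,b}\bR_{x,a}\approx0$. Thus
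\[
\bR_{x,a}\approx\bPi_{x,a}\bR_{x,a}\approx\bPi_{x,a}\sum_b\bR_{x,b}\approx\bPi_{x,a}.
\]
The strategy $(\bPi_{x,a})$ therefore loses with probability $O(\sqrt{\eta_0})$. For a computable choice of $\eta_0$ this contradicts Lemma \ref{lem:mip}.
\end{IEEEproof}

1) \textit{Construction}: Let $\mathbf{A}$ be the adjacency matrix of the graph, and let $\bV=(\bI+\mathbf{A}/(2d))^{1/2}$. Its columns $v_j$ are unit vectors, and for $j\ne l$ the product $v_j^Tv_l$ is $1/(2d)$ on edges and zero otherwise. Also $\frac12\bI\preceq\bV^2\preceq\frac32\bI$. With $\nu_j=\frac14+\frac j{16d}$, put
\begin{gather*}
\bN=\bV\operatorname{diag}(\nu_1,\dots,\nu_d)\bV^{-1},\qquad\bD=\tfrac12(\bN+\bN^T),\qquad\bB=\tfrac12(\bN-\bN^T),\\
\bS=\tfrac1\omega\bD^{1/2}\bV^2\bD^{1/2},\qquad\bLa=\bD^{-1/2}\bN^T\bN\bD^{-1/2}.
\end{gather*}
The operator norm of $\bN-\frac14\bI$ is at most $\sqrt3/16$, so the stated bounds on $\bD$ and $\bS$ hold.

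Write $\bK=\bD^{1/2}\bP\bD^{1/2}$, so that $0\preceq\bK\preceq\bD$ means $0\preceq\bP\preceq\bI$. Expanding $\bN=\bD+\bB$ gives $\tau(\bN^T\bP\bN\bP)=\tau(\bD\bP\bD\bP)+\tau(\bB^T\bP\bB\bP)$. Hence
\begin{equation}\label{eq:sos}
\tr(\bLa\bar\bK)-\tau(\bK^2)=\tau(\bN^T\bN\bP)-\tau(\bD\bP\bD\bP)=\|(\bI-\bP)^{1/2}\bN\bP^{1/2}\|_\tau^2+\|\bP^{1/2}\bB\bP^{1/2}\|_\tau^2.
\end{equation}
This proves part 1) of the theorem.

2) \textit{The halting case}: Put $\bP=\sum_j\bP_j\otimes v_jv_j^T$. For $j\ne l$, either $\bP_j\bP_l=0$ or $v_j^Tv_l=0$, so $\bP$ is a projection. Its diagonal blocks equal $\bV^2/\omega$. The matrix $\bN\bP=\sum_j\nu_j\bP_j\otimes v_jv_j^T$ is symmetric and equals $\bP\bN\bP$. Both terms on the right of (\ref{eq:sos}) therefore vanish, and part 2) follows.

3) \textit{The non-halting case}: Suppose that (\ref{eq:gap}) fails, and now write $\approx$ for equality up to $O(\sqrt\gamma)$. The left side of (\ref{eq:gap}) is the sum of four nonnegative terms: the two in (\ref{eq:sos}), $\tr(\bLa(\bS'-\bar\bK))$ and $\|\bS'-\bS\|^2$. Each is less than $\gamma$. Hence $\bar\bK\approx\bS$, that is, $\bar\bP\approx\bV^2/\omega$.

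In an eigenbasis of $\bP$, the diagonal entries of $\bN$ are those of $\bD$, so they are at least $1/8$. Keeping only these entries in the first term of (\ref{eq:sos}) gives $\tau(\bP-\bP^2)\le64\gamma$. Thus $\bP^2\approx\bP$. Moreover,
\[
\bN\bP-\bP\bN^T=(\bI-\bP)\bN\bP-\bP\bN^T(\bI-\bP)+2\bP\bB\bP\approx0.
\]
Write $\bP=\sum_{j,l}\bP_{jl}\otimes v_jv_l^T$. The $n\times n$ matrices $\bP_{jl}$ are the components of $\bV^{-1}\bP\bV^{-1}$, so $0\preceq\bP_{jj}\preceq2\bI$. The last display says that $(\nu_j-\nu_l)\bP_{jl}\approx0$, so $\bP_{jl}\approx0$ for $j\ne l$. Now $\bP^2\approx\bP$ gives $\bP_{jj}^2\approx\bP_{jj}$ and $(v_j^Tv_l)\bP_{jj}\bP_{ll}\approx0$ for $j\ne l$. The relation $\bar\bP\approx\bV^2/\omega$ gives $\tau(\bP_{jj})\approx1/\omega$. For a computable choice of $\gamma$ this contradicts Lemma \ref{lem:graph}. \hfill$\blacksquare$

\section{Proof of Theorem \ref{th:gauss}}\label{app:gauss}
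Here $S=S^n$, and $z,v,x\in\mathbb{R}^{nd}$ denote whole blocks.

\textit{Achievability}: Take $\bK$ from part 2) of Theorem \ref{th:matrix}. Let $z\sim\mathcal{N}(0,\bD)$, $x=\bK\bD^{-1}z$ and $v=2x-z$. Then $\Cov(x)=\Cov(z,x)=\bK$, so $z-x$ is independent of $x$. Consequently $v=x-(z-x)\sim\mathcal{N}(0,\bD)$ and $\Cov(v,x)=\bK$. Thus $A^n$ and $E^n$ are standard Gaussian, $D_E=0$, $\bS'=\bS$ and $\bar P_C=Q_1$. Furthermore,
\begin{IEEEeqnarray*}{rCl}
D_C&=&\tfrac1{2n}\big[\delta\tr\bK-\log\det(\bI+\delta\bK)\big]=\tfrac{\delta^2}4\tau(\bK^2)+O(\delta^3),\\
D_A&=&-\tfrac1{2n}\log\det\big(\bI-\delta\bK(\bI+\delta\bK)^{-1}\bK\big)=\tfrac\delta2\tau(\bK^2)+O(\delta^2).
\end{IEEEeqnarray*}
Since $\tau(\bK^2)=\tr(\bLa\bS)$ and $\frac14-\frac16-\frac1{12}=0$, (\ref{eq:PhiG}) is $O(\delta^3)$. Finally, $\frac1nI(S;A^n|C^n)=-\frac12\log\det(\bI-\bD)-D_A$.

\textit{Converse}: For random vectors or matrices, put $\ip ab=\frac1n\E\tr(a^Tb)$ and $|a|^2=\ip aa$. Write $i(\cdot\,;\cdot)=\frac1nI(\cdot\,;\cdot)$. Let $\epsilon$ be small, with $1/\epsilon$ an integer at least $4$. We take $\delta$ small in terms of $\epsilon$, and $O_\epsilon(\cdot)$ hides constants that may also depend computably on $\epsilon$. We may assume $\Phi_\theta(S)\ge-\mu\delta^2$, since otherwise there is nothing to prove. By (\ref{eq:PhiG}),
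\begin{equation}\label{eq:assume}
\tfrac\delta3D_A+D_E\le D_C+\delta^2.
\end{equation}

1) \textit{Two tools}: Let $V$ be side information such that $(S,V)$ is independent of the noises in $A^n$ and $E^n$. Put $\Delta_E(V)=\frac1nD(P_{E^n|V}\|Q_0^n|P_V)$, and define $\Delta_A(V)$ in the same way. By the chain rule and data processing,
\begin{equation}\label{eq:Delta}
\Delta_E(V)\le D_E+i(S;V),\qquad\Delta_A(V)\le D_A+i(S;V),\qquad\Delta_A(C^n,V)\le D_A+i(S;V),
\end{equation}
where the last bound requires $(S,V)$ to be independent of the noise in $C^n$ as well. Let $\bM$ be a symmetric matrix that is a function of $V$ and has operator norm at most $1/2$. Then
\begin{equation}\label{eq:DV}
|\E[z|V]|^2\le2\Delta_E(V),\qquad\ip z{\bM z}-\ip\bM\bD\le2\Delta_E(V)+|\bM|^2,
\end{equation}
and the same holds for $v$ with $\Delta_A(V)$. Indeed, for each value of $V$, apply the inequality $\E_Pf\le D(P\|Q)+\log\E_Q\exp f$ with $Q=Q_0^n$. Use $f(w)=w^T\E[z|V]$ for the first bound. For the second, use $f(w)=\frac12w^T\bM w$ and $-\log(1-a)\le a+a^2$ for $|a|\le1/2$.

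An \emph{observation of strength $t$} is $y_t=tx+g$, where $g\sim\mathcal{N}(0,t\bI)$ is fresh noise. For example, $\sqrt\delta\,C^n$ has strength $\delta$. The sum of two observations is a sufficient statistic for both, and strengths add. We have $i(S;y_t)\le t|x|^2/2$. The I-MMSE formula \cite{gsv} states that $I(x;y_t|V)=\frac12\int_0^t\E\|x-\E[x|V,y_s]\|^2ds$. Equivalently,
\begin{equation}\label{eq:immse}
\tfrac1nD\big(P_{y_t|V}\,\|\,\mathcal{N}(0,t\bI)\,|\,P_V\big)=\frac12\int_0^t|\E[x|V,y_s]|^2\,ds,
\end{equation}
and the integrand is nondecreasing in $s$.

2) \textit{A priori bounds}: Taking $\bM=\bI/2$ in (\ref{eq:DV}) gives $|x|^2\lesssim1+D_A+D_E$. By (\ref{eq:immse}), (\ref{eq:DV}) and the inequality $(\frac{a+b}2)^2\le\frac7{24}a^2+\frac74b^2$,
\[
D_C\le\frac\delta2|\E[x|C^n]|^2\le\frac{7\delta}{24}D_A+\frac{7\delta}4D_E+\frac{7\delta^2}8|x|^2.
\]
Substitute this in (\ref{eq:assume}). Since $7/24<1/3$, for small $\delta$ we get
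\begin{equation}\label{eq:apriori}
D_A\lesssim\delta,\qquad D_E\lesssim\delta^2,\qquad|x|\lesssim1,\qquad\text{and so}\qquad|\E[x|V]|^2\lesssim\delta+i(S;V)\ \text{ for all }V.
\end{equation}

3) \textit{Choice of side information}: Let $U$ maximize $|\E[x|U]|^2-i(S;U)/\epsilon$ over all random variables jointly distributed with $S$. The maximum is the value of the upper concave envelope of a continuous function on a finite-dimensional simplex, so a finite $U$ attains it. It is nonnegative, so (\ref{eq:apriori}) gives
\begin{equation}\label{eq:U}
i(S;U)\lesssim\epsilon\delta.
\end{equation}
Comparing $U$ with $(U,V)$ shows that, for every $V$,
\begin{equation}\label{eq:opt}
|\E[x|U,V]-\E[x|U]|^2\le i(S;V|U)/\epsilon.
\end{equation}

For an observation $y$ of strength $t$, put $m_t(y)=\E[x|U,y]-\E[x|U]$ and $e(t)=|m_t(y)|^2$. By (\ref{eq:apriori}), $e(t)\lesssim\delta+t$. If $y,y'$ are observations of strengths $t,t'$, then (\ref{eq:immse}) with $V=(U,y)$ and (\ref{eq:apriori}) give
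\begin{equation}\label{eq:two}
i(y;y'|U)\lesssim t'(\delta+t+t').
\end{equation}
Now let $t'=t$, and put
\[
\sigma(t)=\ip{m_t(y)}{m_t(y')}=|\E[m_t(y)|U,S]|^2.
\]
Draw $\tilde S$ from the posterior law of $S$ given $(U,y)$, using fresh randomness. Then $(\tilde S,U)$ has the law of $(S,U)$, and $i(\tilde S;y'|U)\le i(y;y'|U)$. Applied to $\tilde S$ and $V=y'$, (\ref{eq:opt}) says that $|\E[m_t(y)|U,y']|^2\le i(y;y'|U)/\epsilon$. By the Cauchy--Schwarz inequality and (\ref{eq:two}),
\begin{equation}\label{eq:sigma}
\sigma(t)=O_\epsilon(\delta^{3/2})\le\epsilon^2t\qquad\text{for }\epsilon\delta\le t\le4^{1/\epsilon}\delta.
\end{equation}

4) \textit{A strength at which the estimator is linear}: Let $t_0$ maximize $e(t)/t$ on $[\epsilon\delta,\delta]$. Put $t_j=2^jt_0$ and $\rho_j=e(t_j)/t_j$ for $0\le j\le2/\epsilon$. For $j\ge1/\epsilon$ we have $t_j\ge\delta/\epsilon$, and hence $\rho_j\lesssim1$. For two observations $y,y'$ of strength $t$, the tower property gives
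\[
\zeta(t):=|m_{2t}(y+y')-m_t(y)-m_t(y')|^2=e(2t)-2e(t)+2\sigma(t).
\]
By (\ref{eq:sigma}), $\rho_{j+1}-\rho_j\ge\zeta(t_j)/(2t_j)-\epsilon^2$. Sum this over $1/\epsilon\le j<2/\epsilon$. We find an index $j$ in this range such that $t=t_j$ satisfies
\begin{equation}\label{eq:scale}
\zeta(t)\lesssim\epsilon t,\qquad\rho_0\le\rho_j+2\epsilon\lesssim1,\qquad\delta/\epsilon\le t\le4^{1/\epsilon}\delta.
\end{equation}
We fix this $t$, and write $y=tx+g$ and $y'=tx+g'$.

Condition on $(U,S)$, so that $g$ and $g'$ are independent Gaussian vectors. Expand $m_{2t}(y+y')=\sum_kf_k(g+g')$ in Hermite components of degree $k$. The conditional expectation of $f_k(g+g')$ given $g$ retains the fraction $2^{-k}$ of its squared norm. So the squared distance of $m_{2t}(y+y')$ from the space of sums of a function of $g$ and a function of $g'$ is $\sum_{k\ge2}(1-2^{1-k})|f_k|^2$. It follows that $\sum_{k\ge2}|f_k|^2\le2\zeta(t)$. Hence the components of degree at least two of $m_t(y)+m_t(y')$, and therefore those of $m_t(y)$, have total squared norm $O(\epsilon t)$.

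The component of degree zero of $m_t(y)$ has squared norm $\sigma(t)$. The Jacobian of $m_t$ is $\Cov(x|U,y)$, so by Gaussian integration by parts the component of degree one is $\bL g$, where
\[
\bL=\E[\Cov(x|U,y)\,|\,U,S]\succeq0.
\]
We conclude that
\begin{equation}\label{eq:linear}
|m_t(y)-\bL g|^2\lesssim\epsilon t,\qquad\rho_0\le|\bL|^2+O(\epsilon),\qquad|\bL|\lesssim1.
\end{equation}

5) \textit{The matrix $\bL$ is nearly determined by little information}: Put $u=y+y'$ and $w=(g-g')/2$. Then $y=u/2+w$, and $w\sim\mathcal{N}(0,\frac t2\bI)$ is independent of $(U,S,u)$. The matrix $\bL'=\frac2t\E[m_t(u/2+w)w^T|U,u]$ is a function of $U^*=(U,u)$. Given $(U,S,u)$, the part of $m_t(y)-\bL g$ that is linear in $w$ is $(\bL'-\bL)w$. By Bessel's inequality and (\ref{eq:linear}), $|\bL'-\bL|^2\lesssim\epsilon$. The matrix $\bK=\E[\bL|U^*]\succeq0$ is at least as close to $\bL$ as $\bL'$ is. Hence
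\begin{equation}\label{eq:rho}
\rho_0\le|\bK|^2+O(\epsilon),\qquad|\bK|\lesssim1.
\end{equation}

Take a third observation $y''=tx+g''$, and draw a new $\tilde S$ from the posterior law given $(U,y'')$. By (\ref{eq:U}) and (\ref{eq:two}),
\[
i(\tilde S;U^*)\le i(S;U)+i(y'';u|U)\lesssim\epsilon\delta.
\]
With $\hat x=\E[x|U,y'']$, we have $\E[\tilde x\tilde x^T|U^*]=\E[\Cov(x|U,y'')+\hat x\hat x^T|U^*]$. Given $(U,S)$, the vector $y''$ is independent of $u$. Under this conditioning the covariance term has mean $\bL$. Also $\hat x$ has linear part $\bL g''$, so $\hat x\hat x^T$ has mean at least $t\bL^2$. Finally, $\E[\bL^2|U^*]\succeq\bK^2$.

Since $(\tilde S,U)$ has the law of $(S,U)$, we may rename $\tilde S$ as $S$ and generate the channel outputs from it afresh. We have obtained side information $U^*$, which determines $U$ and $\bK$, such that
\begin{equation}\label{eq:star}
i(S;U^*)\lesssim\epsilon\delta,\qquad\E[xx^T|U^*]\succeq\bK+t\bK^2.
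\end{equation}

6) \textit{The matrix $\bK$ is nearly below $\bD$}: By (\ref{eq:Delta}), (\ref{eq:apriori}) and (\ref{eq:star}), both $\Delta_A(U^*)$ and $\Delta_E(U^*)$ are $O(\delta)$. Let $\bH$ be the positive part of $\bK-\bD$, and let $\bM=\min\{t\bH,1/2\}$ in the sense of functional calculus. Since $xx^T\preceq\frac12(zz^T+vv^T)$, (\ref{eq:DV}) and (\ref{eq:star}) give
\[
\ip\bM{\bK-\bD+t\bK^2}\le O(\delta)+|\bM|^2.
\]
We use three facts: $\bK^2\succeq\frac12(\bK-\bD)^2-\bD^2$; $|\bM|\le t|\bH|$; and $\min\{th,\frac12\}(h+\frac t2h^2)\ge\frac t4h^2$ for $h\ge0$. They yield
\[
\tfrac t4|\bH|^2\le O(\delta)+t^2|\bH|^2+O(t^2|\bH|).
\]
By (\ref{eq:scale}), $|\bH|^2\lesssim\delta/t+t^2\lesssim\epsilon$. Put
\[
\bK'=\bD^{1/2}\min\{\bD^{-1/2}\bK\bD^{-1/2},1\}\bD^{1/2}.
\]
Then $0\preceq\bK'\preceq\bD$ and $\bK'\preceq\bK$. We have $\bD^{-1/2}\bK\bD^{-1/2}-\bI\preceq\bD^{-1/2}\bH\bD^{-1/2}$, so the positive part of the left side has Frobenius norm at most that of the right side. Thus $|\bK-\bK'|\lesssim\sqrt\epsilon$, and (\ref{eq:rho}) becomes
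\begin{equation}\label{eq:rho2}
\rho_0\le|\bK'|^2+O(\sqrt\epsilon).
\end{equation}

7) \textit{Bounds on $D_C$ and $D_A$}: Put $\bar v=\E[v|U]$ and $\bar z=\E[z|U]$. By (\ref{eq:DV}), (\ref{eq:apriori}) and (\ref{eq:U}), $|\bar v|^2\lesssim\delta$ and $|\bar z|^2\lesssim\epsilon\delta$. Hence $|\E[x|U]|^2\le\frac14|\bar v|^2+O(\sqrt\epsilon\,\delta)$. By the choice of $t_0$ and monotonicity, $e(s)\le\rho_0\max\{s,\epsilon\delta\}$ for $s\le\delta$. Conditioning on $U$ can only increase the divergence $D_C$. So (\ref{eq:immse}) and (\ref{eq:rho2}) give
\begin{equation}\label{eq:DC}
D_C\le\frac\delta2|\E[x|U]|^2+\frac12\int_0^\delta e(s)\,ds\le\frac\delta8|\bar v|^2+\frac{\delta^2}4|\bK'|^2+O(\sqrt\epsilon\,\delta^2).
\end{equation}

Next, apply (\ref{eq:DV}) to $z$ and to $v$ with $\bM=\pm\sqrt\delta\,\bK'$. This shows that $\ip z{\bK'z}$ and $\ip v{\bK'v}$ are both within $O(\sqrt\delta)$ of $\ip{\bK'}\bD$. Using (\ref{eq:star}) and $\bK\succeq\bK'\succeq0$, we get
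\[
\ip v{\bK'x}=\ip x{\bK'x}+\tfrac14\big(\ip v{\bK'v}-\ip z{\bK'z}\big)\ge|\bK'|^2-O(\sqrt\delta).
\]
Consider the estimator $f=\bar v+\bK'\sqrt\delta\,C^n$ of $v$. It satisfies
\[
\ip vf=|\bar v|^2+\delta\ip v{\bK'x},\qquad|f|^2=|\bar v+\delta\bK'x|^2+\delta|\bK'|^2=|\bar v|^2+\delta|\bK'|^2+O(\delta^{3/2}).
\]
By (\ref{eq:Delta}) and (\ref{eq:DV}),
\[
D_A+i(S;U^*)\ge\tfrac12|\E[v|C^n,U^*]|^2\ge\ip vf-\tfrac12|f|^2.
\]
Therefore
\begin{equation}\label{eq:DA}
D_A\ge\frac12|\bar v|^2+\frac\delta2|\bK'|^2-O(\epsilon\delta).
\end{equation}
Since $\frac18<\frac16$, (\ref{eq:DC}) and (\ref{eq:DA}) imply $D_C-\frac\delta3D_A\le\frac{\delta^2}{12}|\bK'|^2+O(\sqrt\epsilon\,\delta^2)$.

8) \textit{Conclusion}: The Gaussian law maximizes entropy for a given second moment matrix, and $\|\bS'\|\lesssim1$. Hence
\[
D(\bar P_C\|Q_1)\ge D\big(\mathcal{N}(0,\bI+\delta\bS')\|Q_1\big)\ge c\,\delta^2\|\bS'-\bS\|^2
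\]
for a computable $c>0$. Now (\ref{eq:PhiG}) gives
\[
\Phi_\theta(S)\le-\frac{\mu\delta^2}{12}\big[\tr(\bLa\bS')-|\bK'|^2\big]-\lambda c\,\delta^2\|\bS'-\bS\|^2+O(\sqrt\epsilon\,\delta^2).
\]
By (\ref{eq:star}), $\E\bar\bK'\preceq\bS'$. So the bracket is nonnegative, by part 1) of Theorem \ref{th:matrix}. To apply part 3) to the random matrix $\bK'$, let $\bK_m$ be the direct sum of $m$ independent copies of it. Use (\ref{eq:gap}) at block length $mn$, with $\bS'-\E\bar\bK'+\bar\bK_m$ in place of $\bS'$, and let $m\to\infty$. The law of large numbers gives
\[
\tr(\bLa\bS')-|\bK'|^2+\|\bS'-\bS\|^2\ge\gamma.
\]
Thus $\Phi_\theta(S)\le-\big(\min\{\mu/12,\lambda c\}\,\gamma-O(\sqrt\epsilon)\big)\delta^2$. Choose first $\epsilon$ and then $\delta_0$ small enough. All constants are computable, and none depends on $n$. \hfill$\blacksquare$

\section{Complementary Lemmas}\label{app:lem}
The three lemmas below are standard. The first is the telescoping argument of \cite{ck}, the second is a form of the leftover hash lemma \cite{ill}, and the third is a variant of the continuity estimates in \cite{pw}.

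\begin{lem}\label{lem:hybrid}
Let $P,P'$ be channels on a finite input alphabet, with outputs $Y,Y'$. Suppose that a function $c$ satisfies $I(p,P)-I(p,P')\le\E_pc$ for all $p$. If $U\to X^n\to(Y^n,Y'^n)$, then
\[
I(X^n;Y^n|U)-I(X^n;Y'^n|U)\le\sum_{i=1}^n\E c(X_i).
\]
\end{lem}
\begin{IEEEproof}
Take $Y$ and $Y'$ conditionally independent given the input, and put $U_i=(U,Y^{i-1},Y'_{i+1},\dots,Y'_n)$. Exchanging one output at a time shows that the left side equals $\sum_i[I(X_i;Y_i|U_i)-I(X_i;Y_i'|U_i)]$. Apply the hypothesis for each value of $U_i$.
\end{IEEEproof}

\begin{lem}\label{lem:hash}
Let $X$ be finite, and let $p$ be the law of a function $\phi(X)$. Let $F$ be a random function, independent of $X$, with $\Pr\{F(a)=F(a')\}\le\kappa$ whenever $\phi(a)\ne\phi(a')$. Then
\[
H(F(X)|F)\ge-\E\log\big[p(\phi(X))+\kappa\,(1-p(\phi(X)))\big].
\]
\end{lem}
\begin{IEEEproof}
For fixed $a$, the mean over $F$ of $\Pr\{F(X)=F(a)\,|\,F\}$ is at most $p(\phi(a))+\kappa(1-p(\phi(a)))$. Apply Jensen's inequality to $-\log$, and average over $a$.
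\end{IEEEproof}

\begin{lem}\label{lem:lip}
Let $a,b$ be random vectors in $\mathbb{R}^m$ with subgaussian tails, and let $g$ be standard Gaussian and independent of $(a,b)$. Then $|h(a+g)-h(b+g)|\le(m\,\E\|a-b\|^2)^{1/2}$.
\end{lem}
\begin{IEEEproof}
Let $p_s$ be the density of $y_s=a+s(b-a)+g$. It satisfies $\partial_sp_s=-\operatorname{div}(p_s\,\E[b-a|y_s])$ and $\nabla\log p_s=-\E[g|y_s]$. Integration by parts gives $\frac d{ds}h(y_s)=\E\big[(b-a)^T\E[g|y_s]\big]$. Apply the Cauchy--Schwarz inequality and integrate over $0\le s\le1$.
\end{IEEEproof}

\begin{thebibliography}{99}
\bibitem{shannon} C. E. Shannon, ``Communication theory of secrecy systems,'' \emph{Bell Syst. Tech. J.}, vol. 28, 1949.
\bibitem{wyner} A. D. Wyner, ``The wire-tap channel,'' \emph{Bell Syst. Tech. J.}, vol. 54, 1975.
\bibitem{ck} I. Csisz\'ar and J. K\"orner, ``Broadcast channels with confidential messages,'' \emph{IEEE Trans. Inf. Theory}, vol. 24, 1978.
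\bibitem{bmk} G. Bagherikaram, A. S. Motahari, and A. K. Khandani, ``Secrecy rate region of the broadcast channel with an eavesdropper,'' arXiv:0910.3658, 2009.
\bibitem{eu} E. Ekrem and S. Ulukus, ``Secrecy capacity of a class of broadcast channels with an eavesdropper,'' \emph{EURASIP J. Wireless Commun. Netw.}, 2009; arXiv:0812.0319.
\bibitem{bp} M. Benammar and P. Piantanida, ``Secrecy capacity region of some classes of wiretap broadcast channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 61, 2015; arXiv:1407.5572.
\bibitem{eumimo} E. Ekrem and S. Ulukus, ``The secrecy capacity region of the Gaussian MIMO multi-receiver wiretap channel,'' \emph{IEEE Trans. Inf. Theory}, vol. 57, 2011.
\bibitem{ny} C. Nair and M. Yazdanpanah, ``Sub-optimality of superposition coding region for three receiver broadcast channel with two degraded message sets,'' in \emph{Proc. IEEE ISIT}, 2017.
\bibitem{hll} M. Huang, Y. Liu, and Y. Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869, 2026.
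\bibitem{ss} F. Salek and G. Smith, ``A single-letter characterization of the broadcast channel capacity region,'' arXiv:2612.20853.
\bibitem{wyd} R. Wydaeghe, ``The uncomputability of Gaussian network capacity,'' arXiv:2612.51166.
\bibitem{mip} Z. Ji, A. Natarajan, T. Vidick, J. Wright, and H. Yuen, ``$\mathrm{MIP}^*=\mathrm{RE}$,'' arXiv:2001.04383, 2020.
\bibitem{mrv} L. Man\v{c}inska, D. E. Roberson, and A. Varvitsiotis, ``Deciding the existence of perfect entangled strategies for nonlocal games,'' arXiv:1506.07429, 2015.
\bibitem{mssv} L. Man\v{c}inska, P. Spaas, T. Spirig, and M. Vernooij, ``Gap-preserving reductions and RE-completeness of independent set games,'' arXiv:2505.05253, 2025.
\bibitem{mont} A. Montanari, ``Estimating random variables from random sparse observations,'' \emph{Eur. Trans. Telecommun.}, vol. 19, 2008.
\bibitem{bcv} L. Bowen, M. Chapman, and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173.
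\bibitem{gsv} D. Guo, S. Shamai, and S. Verd\'u, ``Mutual information and minimum mean-square error in Gaussian channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 51, 2005.
\bibitem{ill} R. Impagliazzo, L. A. Levin, and M. Luby, ``Pseudo-random generation from one-way functions,'' in \emph{Proc. ACM STOC}, 1989.
\bibitem{pw} Y. Polyanskiy and Y. Wu, ``Wasserstein continuity of entropy and outer bounds for interference channels,'' \emph{IEEE Trans. Inf. Theory}, vol. 62, 2016.
\end{thebibliography}

\end{document}
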